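\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm,centering]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Montgomery--Yang and minimal genus for definite $4$-manifolds]{The Montgomery--Yang problem and the minimal genus problem for definite $4$-manifolds}
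\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Montgomery--Yang type bound in every rank: a simply-connected smooth $4$-manifold with a definite intersection form of rank $r$, bounded by nontrivial lens spaces, has at most $2r^2+Cr$ boundary components. We also prove that in every closed definite $4$-manifold with $H_1=0$ the minimal genus grows quadratically on all homology classes, including the primitive ones. Consequently, no connected sum of copies of $\CP^2$ slices every knot. Both theorems come from a new inequality, an analog of the signature inequalities of Rokhlin and Casson--Gordon for line bundles that are not flat but have small square. Its proof is finite-dimensional: we count the ends of a real analytic curve of $SO(2,1)$-connections on a triangulation.
\end{abstract}

\maketitle

\section{Introduction}

A smooth circle action is called \emph{pseudo-free} if it has no fixed points and only finitely many non-free orbits. Given such an action on a closed simply-connected $5$-manifold $M$, delete invariant neighborhoods of the non-free orbits and pass to the quotient. The result is a simply-connected smooth $4$-manifold $X$ with $b_2(X)=b_2(M)+1$, bounded by one lens space for each non-free orbit. The basic question is how many lens spaces can occur.

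\begin{conjecture}[Montgomery--Yang problem, \cite{MY}]\label{conj:MY}
If $b_2(X)=1$, then $\partial X$ has at most three components.
\end{conjecture}

Jo, Park and Park \cite{JPP} recently settled the algebraic version, in which $X$ is obtained from a rational homology projective plane by deleting its singular points. Their proof depends on the orbifold Bogomolov--Miyaoka--Yau inequality, which leaves at most four singular points. Koll\'ar \cite{Kol} conjectured a smooth substitute for this inequality, noted that there is none in the topological category, and asked what happens when $b_2>1$. Our first goal is to give a smooth bound for definite manifolds of every rank.

\begin{theorem}\label{thm:MY}
There is a constant $C$ with the following property. Let $X$ be a compact, simply-connected, smooth $4$-manifold whose boundary consists of $n$ lens spaces other than $S^3$. If the intersection form of $X$ is definite of rank $r$, then
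\[
n\leq 2r^2+Cr .
\]
\end{theorem}

Connected sums of weighted projective planes give examples with $n=3r$, so the bound has to grow with $r$.

The case of a single lens space already contains a classical problem, since the complement of an embedded sphere of nonzero square is bounded by a lens space. Rokhlin \cite{Rok} and Hsiang--Szczarba \cite{HS} proved that the genus of a surface in a \emph{divisible} class of a definite $4$-manifold grows quadratically with the class. Variants of the $10/8$ theorem give further bounds under divisibility or parity assumptions \cite{Bry}. These methods do not reach general primitive classes; see \cite{MMRS} for the case of $\CP^2\#\CP^2$. Our second goal is a quadratic bound for all classes.

\begin{theorem}\label{thm:genus}
There is a constant $C$ with the following property. Let $Z$ be a closed smooth $4$-manifold with $H_1(Z;\Z)=0$ and a definite intersection form of rank $r\geq1$. Then every smoothly embedded, closed, connected, oriented surface $\Sigma\subset Z$ of genus $g$ satisfies
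\[
\bigl|[\Sigma]^2\bigr|\leq (Cr)^r\,(g+1).
\]
In particular, only finitely many classes in $H_2(Z;\Z)$ are represented by spheres.
\end{theorem}

\begin{corollary}\label{cor:slice}
Fix $r$ and $g$. For all large $d$, the torus knot $T_{d,d-1}$ bounds no smooth surface of genus $g$ in $Z\setminus B^4$, for any closed positive definite $Z$ with $H_1(Z;\Z)=0$ and $b_2(Z)\leq r$.
\end{corollary}

There is no condition here on the homology class of the surface. Both statements fail topologically. In $\#^r\CP^2$ every primitive class is represented by a locally flat torus, and for $r\geq2$ every knot bounds a locally flat disk \cite{LW,KPRT}. Marengon and Mihajlovi\'c \cite{MM} point out that primitive classes are the obstacle to finding a knot that is not smoothly slice in $\#^r\CP^2$.

Both theorems follow from one inequality. Let $X$ be a compact, connected, oriented, smooth $4$-manifold with $H_1(X;\Z)=0$ whose boundary components $Y_1,\dots,Y_n$ are lens spaces. A class $e\in H^2(X;\Z)$ has a rational square $e^2$. We use the following notation.
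\begin{itemize}
\item $\chi_i\colon\pi_1(Y_i)\to SO(2)$ is the character with Euler class $e|_{Y_i}$, and $n(e)$ is the number of nontrivial $\chi_i$.
\item If $m$ copies of $\partial X$ bound a manifold $W$ over which the $\chi_i$ extend to a character $\chi$, then $\rho(e)=\frac1m(\sigma(W)-\sigma_\chi(W))$, where $\sigma_\chi$ is the twisted signature \cite{APS,CG}. The index theorem gives $2e^2-\rho(e)\in\Z$.
\item $\beta(X,e)=b_2^+(X)+1+e^2-\tfrac12\bigl(n(e)+\rho(e)\bigr)$.
\end{itemize}

\begin{theorem}\label{thm:main}
There are universal constants $\epsilon,C>0$ such that the following holds whenever $0<e^2<\epsilon$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $X$ is positive definite and $\pm e$ are the only classes in $e+2H^2(X;\Z)$ of square $e^2$, then $\beta(X,e)\geq0$.
\item Suppose that $b_2^-(X)=1$, that $\partial X$ is connected, and that $X$ contains a closed connected surface $F$ of genus $g$ with $[F]^2=-1$ and $\langle e,[F]\rangle=0$. Then $\beta(X,e)\geq-C(g+1)$.
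\end{enumerate}
\end{theorem}

For a flat line bundle, the expression $\beta$ is the difference $b^+-b^1$ of twisted Betti numbers, and the inequalities of \cite{Rok,HS,CG} come from bounding $b^1$. Our line bundle has no flat connection, so there is no twisted homology to work with.

We now outline the proof of Theorem \ref{thm:main}. As in the argument of Fintushel and Stern \cite{FS}, we produce a one-dimensional moduli space with a single reducible point. We use the noncompact group $SO(2,1)$ and a discrete version of the Kapustin--Witten equations \cite{KW}, whose index at the reducible point is $-\beta$. Solutions of the differential equations can diverge in a very singular way \cite{Tau}. We therefore work on a triangulation of bounded geometry, where the bound $e^2<\epsilon$ keeps every solution almost flat. The main work is to choose metrics on the fibers, by means of medians in the hyperbolic plane, for which Poincar\'e duality holds uniformly, however large the holonomy is. The moduli space is then a real analytic curve. It is not compact, but its ends are paired by analytic continuation through infinity, and this contradicts the existence of exactly one boundary point.

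Several ingredients are borrowed. Signatures of almost flat bundles go back to Connes--Gromov--Moscovici \cite{CGM} and Gromov \cite{Gro2}, and we use the algebraic signature operator of Higson and Roe \cite{HR}. Characteristic numbers of almost flat lattice connections were introduced by L\"uscher \cite{Lus}. The pairing of half-branches is the one-dimensional case of Sullivan's parity theorem \cite{Sul}. Theorem \ref{thm:MY} also uses the Fintushel--Stern argument itself and, as in \cite{JPP}, Donaldson's diagonalization theorem.

\begin{remark}
For $r=1$ our proof gives $n\leq3$ whenever $|H_1(\partial X)|>1/\epsilon$. We have not computed $\epsilon$, so we do not claim Conjecture \ref{conj:MY} for the finitely many remaining orders. We do not expect the dependence on $r$ in Theorems \ref{thm:MY} and \ref{thm:genus} to be sharp, and we obtain no bound on $n$ for indefinite manifolds.
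\end{remark}

\subsection*{Organization of the paper}
Section \ref{sec:tri} constructs the triangulations. Section \ref{sec:dual} proves uniform Poincar\'e duality, and Section \ref{sec:sign} computes the signature at an abelian connection. We prove Theorem \ref{thm:main} in Section \ref{sec:main} and deduce the other results in Section \ref{sec:app}. The letter $C$ and the symbol $O(\cdot)$ refer to universal constants. We suppress the indices of sequences and pass to subsequences freely.

\section{Triangulations of bounded geometry}\label{sec:tri}

Let $V=\C\oplus\R o$ carry the quadratic form $B(z+co,z+co)=|z|^2-c^2$. Put $G=SO(V)$, with identity component $G_0$. The negative lines in $V$ form the hyperbolic plane $\HH$. Each $h\in\HH$ gives a Euclidean norm $|\cdot|_h$ on $V$, obtained by changing the sign of $B$ on $h$. We identify the Lie algebra of $G$ with $V$, so that $o$ generates the rotation group $SO(2)$ of $\C$.

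\subsection{Two lemmas}
A triangulation is \emph{$k$-bounded} if each vertex lies in at most $k$ simplices. The first lemma is a standard consequence of the theory of fat triangulations.

\begin{lemma}\label{lem:extend}
For each $k$ there is $k'$ such that, for every compact PL manifold $W$ of dimension at most $5$, each $k$-bounded triangulation of $\partial W$ extends to a $k'$-bounded triangulation of $W$.
\end{lemma}

\begin{proof}
Order the vertices. Smooth $\partial W$ and choose a Riemannian metric by induction over the skeleta, each choice depending only on the ordered combinatorial neighborhood. There is no obstruction in these dimensions, and the smoothing extends over $W$. Only finitely many local models occur. Hence the iterated edgewise subdivisions \cite{EG} of $\partial W$ are uniformly bounded, and each consists of uniformly fat simplices of comparable size. Two consecutive subdivisions cobound a uniformly bounded triangulation of $\partial W\times[0,1]$, obtained by coning the cells $\tau\times[0,1]$. So we may assume that the boundary triangulation is arbitrarily fine.

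Cover the complement of a collar by six families of disjoint, nearly isometric charts, and triangulate each chart by a standard grid of the same mesh. Merge these families one at a time with the product triangulation of the collar. By \cite[Section 6]{CMS}, two sufficiently fine fat triangulations of comparable mesh can be merged along their overlap, with fatness and mesh controlled by those of the data; compare \cite{Sau}. Uniform fatness gives the bound $k'$.
\end{proof}

On a lens space we need a triangulation on which almost flat connections cannot diverge.

\begin{lemma}\label{lem:lens}
Every lens space has a $C$-bounded triangulation, a maximal tree, and an oriented edge $a$ with the following property. Let $\gamma$ be a sequence of $G$-valued functions on oriented edges, with $\gamma(\bar c)=\gamma(c)^{-1}$ and $\gamma=1$ on the tree. Suppose that
\begin{itemize}
\item for each triangle with boundary $c_1c_2c_3$ we have $\gamma(c_1)u_1\gamma(c_2)u_2\gamma(c_3)u_3=1$, where $u_j\to1$;
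\item $\|\gamma(a)\|/(1+|\tr\gamma(a)|)$ is bounded.
\end{itemize}
Then $\gamma$ is bounded.
\end{lemma}

\begin{proof}
A triple $\{v,v',v+v'\}$, with $v,v'$ a basis of $\Z^2$, triangulates the torus $\R^2/4\Z^2$ by lattice lines in these three directions. Start with $\{(1,0),(0,1),(1,1)\}$. Repeatedly replace $v$ or $v'$ by the sum of the other two vectors, until the triple contains $(q,p)$. All vectors used have nonnegative coordinates. Join consecutive tori by a product layer, divided into cubes over their common parallelograms. Attach at each end a solid torus made of four cubes, with meridian $(1,0)$ at the first end and $(q,p)$ at the last. Cut each square by a diagonal, using the prescribed one on the tori, and cone off each cube. This triangulates $L(p,q)$.

In the first torus, the tree contains three edges of each horizontal circle and three edges of one vertical circle. The fourth edge of that circle, oriented upward, is $a$. The tree also contains every edge $\{x\}\times[0,1]$ of the product layers and one edge to the center of each cube.

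Let $[c]$ be the limit of $\gamma(c)$ in the projective space of matrices. It is invertible if $\gamma(c)$ is bounded, and otherwise it has rank one. If $c$ is homotopic across a triangle to $c'c''$ and $[c'][c'']\neq0$, then $[c]=[c'][c'']$. Every edge is reached from the tree and $a$ by successively completing triangles, so we are done if $[a]$ is invertible.

Otherwise $[a]$ has rank one and nonzero trace, so $[a]^2=[a]$. The meridian squares show that the horizontal edges of the first torus have limit $1$. By induction, an edge of any of the tori that points in a nonnegative direction has limit $[a]$ if it crosses the row of $a$, and limit $1$ if it does not. This applies to the four consecutive sides of a meridian square of the last solid torus. One of them, say $c$, has limit $[a]$. The other three show that $[\bar c]\in\{1,[a]\}$, so $[\bar c][c]\neq0$. This is impossible, because $\gamma(\bar c)\gamma(c)=1$ and $\gamma(c)$ is unbounded.
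\end{proof}

\subsection{The complex $K$}\label{ss:K}
Let $X$, $e$, and in case (b) also $F$, be as in Theorem \ref{thm:main}. Triangulate each $Y_i$ by Lemma \ref{lem:lens}. In case (b), triangulate a disk bundle around $F$ with $O(g+1)$ copies of finitely many standard pieces, so that $F$ is a full subcomplex whose star lies in the interior. Extend over $X$ by Lemma \ref{lem:extend}. Attach to each $Y_i$ a periodically triangulated cylinder $Y_i\times[0,\ell]$, followed by a cone. We call the result $\cT$, and we call the subcomplexes $Y_i\times\{j\}$ \emph{slices}. The length $\ell$ will be chosen last.

Let $\cT'$ be the $9$-fold edgewise subdivision of $\cT$. Its vertices in a simplex $\tau$ are the \emph{weights} $w$, the ways of distributing nine units among the vertices of $\tau$. Moving one unit is an edge of $\cT'$. Within one simplex of $\cT'$, the weight of each vertex of $\tau$ varies by at most $1$, so the total weight of any set of vertices varies by at most $2$.

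Write $D(\tau)$ for the dual cell of $\tau$. Consider the cells
\[
\kappa=\tau'\times D(\tau),\qquad \tau'\in\cT',\quad\tau'\subset\tau\in\cT,\quad\tau\text{ not a cone point}.
\]
They subdivide the usual handle decomposition, and their union is homeomorphic to $X$. Let $K$ be the barycentric subdivision of this cell complex. It is $C$-bounded, and its simplices are the chains $\kappa_0<\dots<\kappa_k$.

A \emph{block} is a subcomplex $\sigma\times D(\sigma)$ with $\dim\sigma=4$. The blocks are disjoint, and each meets $\partial K$ in at most one point. The $0$-cells are the pairs $(w,\sigma)$. For a subcomplex $\mathcal S\subset\cT$, the union $N(\mathcal S)=\bigcup_{\tau\subset\mathcal S}\tau\times D(\tau)$ is a regular neighborhood of $\mathcal S$.

\section{Almost flat connections and Poincar\'e duality}\label{sec:dual}

\subsection{Medians}
For negative vectors $a,b,c\in V$, put
\[
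m(a,b,c)=B(b,c)\,a+B(c,a)\,b+B(a,b)\,c .
\]
This vector is negative, and its line depends only on the three lines. It lies within a bounded distance of the center $p$ of the triangle $abc$. Indeed, take unit vectors on one sheet of the hyperboloid, and let $R$ be the sum of their distances from $p$. Then $|B(m,p)|\leq Ce^R$ and $|B(m,m)|\geq e^{2R}/C$.

The majority function of nine Boolean variables is a composition of majority functions of three variables \cite{Post}. Fix such an expression and substitute $m$ into it. Given points $h_0,\dots,h_4\in\HH$ and a weight $w$, apply the expression to the list in which $h_i$ occurs $w_i$ times, and call the result $h(w)$. In a tree, the same expression gives the \emph{median}, the unique point at which every branch has weight at most $4$.

A sequence of such $5$-tuples has a finite limit tree $\Gamma$ \cite[Section 6.1]{Gro1}. Its vertices are sequences in $\HH$, and the lengths of its edges tend to infinity. The vertices of any path in $\Gamma$ lie, in order, within a bounded distance of a geodesic. Each $h_i$ stays near a vertex, and $h(w)$ stays near the median $\bar w\in\Gamma$. By the limit of a sequence \emph{seen from} $p$ we mean its limit in the closed disk, after applying isometries that take $p$ to $o$. We need three facts.

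\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} As $w$ runs over the vertices of a simplex of $\cT'$, the points $\bar w$ lie on a path. Otherwise three of them lie in distinct branches at some vertex. For one of the three weights, these branches weigh at least $5$, $3$ and $3$, which is more than nine.
\item\label{M2} Moving a unit of weight to $i$ moves $\bar w$ toward $h_i$, if at all. Indeed, no branch that misses $h_i$ gains weight.
\item\label{M3} Call $p$ a \emph{center} if, seen from $p$, no point at infinity is the limit of points $h_i$ of total weight at least $5$. Then $h(w)$ is a center, and any two centers stay a bounded distance apart. Indeed, if $p$ and $p'$ diverge from each other, each $h_i$ is seen from one of them in the direction of the other.
\end{enumerate}

\subsection{Marked connections}
A \emph{connection} $A$ assigns to each oriented edge of $K$ an element $A_{\kappa\kappa'}=A_{\kappa'\kappa}^{-1}\in G$, viewed as a map $V_{\kappa'}\to V_\kappa$ between copies of $V$. We always require $A$ to be flat on every block and on $\partial K$. In particular, a block has a single fiber $V_\sigma$.

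A \emph{marking} assigns to each vertex $i$ of $\cT$ a point $h_i$ of the hyperbolic plane over the cell $\{i\}\times D(i)$. For a cone point, $h_i$ is instead a parallel section over the corresponding component of $\partial K$. Transport $h_i$ to each corner $(i,\sigma)$. Every block then carries five points, and so it has a point $h(w,\sigma)$ at each of its $0$-cells. We give $V_\kappa$ the norm
\[
|\xi|^2=\sum_{v}|A_{v\kappa}\xi|^2_{h(v)},
\]
where $v$ runs over the $0$-cells of $\kappa$.

A cochain takes a value in $V_{\kappa_0}$ on $\kappa_0<\dots<\kappa_k$. Let $\cC=\bigoplus\cC^k$ be the space of cochains whose restriction to $\partial K$ is a parallel $0$-cochain, with the $\ell^2$-norm $\|\cdot\|$. Let $d$ be the twisted coboundary. Define
\[
Q(a,b)=\sum_\Delta\int_\Delta B(\mathsf Wa\wedge\mathsf Wb),
\]
where $\Delta$ runs over the $4$-simplices, all values are transported to the first vertex of $\Delta$, and $\mathsf W$ denotes the Whitney form. The \emph{curvature} is the $2$-cochain
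\[
\Omega(\kappa_0,\kappa_1,\kappa_2)=\log(A_{\kappa_0\kappa_1}A_{\kappa_1\kappa_2}A_{\kappa_2\kappa_0}).
\]
We use it only when these holonomies $x$ have trace close to $3$. There $\log x=\varphi(\tr x)(x-x^{-1})$ with $\varphi$ analytic.

Suppose that $|\Omega|$ is small everywhere. For any $0$-cell $v$ of $\kappa_0$, a simplex beginning with $\kappa_0$ is a face of one beginning with $v$. Trivialize over that simplex by transport to $v$. Then all the $A_{\kappa\kappa'}$ become $1+O(|\Omega|)$ in the norm $|\cdot|_{h(v)}$. It follows that $d$ and $Q$ are uniformly bounded, and that
\begin{equation}\label{eq:local}
\begin{gathered}
|d^2a|\leq C|\Omega||a|,\qquad|d\Omega|\leq C|\Omega|^2,\\
\bigl|Q(da,b)+(-1)^{\deg a}Q(a,db)\bigr|\leq C\textstyle\sum|\Omega||a||b| .
\end{gathered}
\end{equation}
Here and below, pointwise norms on the right-hand side stand for maxima over nearby simplices.

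\subsection{Limits}
In this subsection we consider a sequence of marked connections with $|\Omega|\to0$ on a fixed finite part of $K$. Distances between marked points may tend to infinity. A sequence of isometries is \emph{small at $p$} if it tends to $1$ in the norm $|\cdot|_p$.

\begin{lemma}\label{lem:collinear}
Let $\sigma,\sigma'$ be $4$-simplices with a common $3$-face $\tau$. For a weight $w$ on $\tau$, let $g_w\colon V_{\sigma'}\to V_\sigma$ be the transport along $\{w\}\times D(\tau)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The distance from $h(w,\sigma)$ to $g_wh(w,\sigma')$ is bounded.
\item For vertices $i,j$ of $\tau$, the isometry $g_jg_i^{-1}$ is a product $uu'$, with $u$ small at $h_j$ and $u'$ small at $h_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a vertex $i$ of $\tau$. By \ref{M2} there is an edge path $i=w_0,\dots,w_k=w$ such that the points $p_l=h(w_l,\sigma)$ follow a geodesic in order, up to a bounded distance. The same holds for $p'_l=h(w_l,\sigma')$. Each triangle in a square $[w_l,w_{l+1}]\times D(\tau)$ has holonomy that is small at its corner. Crossing these squares gives
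\begin{equation}\label{eq:squares}
g_w=Ug_iU',\qquad U=u_k\cdots u_0,\quad U'=u'_0\cdots u'_k,
\end{equation}
with $u_l$ small at $p_l$ and $u'_l$ small at $p'_l$. After absorbing a small factor into $u_0$, we may assume that $g_ip'_0=p_0$.

We claim that $u_l\cdots u_0p_0$ and $p_0$ have the same limit seen from $p_l$. Assume this for $l$. They then have the same limit seen from $p_{l+1}$. This is clear if $p_l$ and $p_{l+1}$ stay close. Otherwise their common limit differs from the direction of $p_{l+1}$, so from $p_{l+1}$ both are seen in the direction of $p_l$. Applying $u_{l+1}$ does not change this limit, and the claim follows by induction.

Thus $Up_0$ and $p_0$ look the same from $h(w,\sigma)$. Likewise $U'^{-1}p'_0$ and $p'_0$ look the same from $h(w,\sigma')$, and $g_wU'^{-1}p'_0=Up_0$. Let $i$ vary over the vertices of $\tau$. Both $h(w,\sigma)$ and $g_wh(w,\sigma')$ are centers of the resulting points $Up_0$, so (i) follows from \ref{M3}.

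For (ii), take $w=j$. The points $p_l$ stay near $h_i$ at first and near $h_j$ afterwards, so \eqref{eq:squares} becomes $U_j^{-1}g_jU_j'^{-1}=U_ig_iU'_i$, each factor being small at the indicated vertex. Now move the primed factors across $g_i$ and $g_j$.
\end{proof}

In orthonormal frames, the maps $A_{\kappa\kappa'}$ with $\kappa<\kappa'$ and the forms $B$ are bounded, so we may assume that they converge. The limit maps compose exactly, but they need not be invertible. They define a constructible sheaf $\mathcal V$, with stalk $V_{\kappa_0}$ on the open simplex $\kappa_0<\dots<\kappa_k$, and a pairing $\mathcal V\otimes\mathcal V\to\R$. Extend $\mathcal V$ over the cones on $\partial K$ by direct image. The limit of $(\cC,d)$ computes the cohomology of $\mathcal V$, and the limit of $Q$ computes the cup product.

\begin{lemma}\label{lem:sheaf}
The pairing makes $\mathcal V$ Verdier self-dual. Moreover, $H^2(\sigma;\mathcal V)=0$ for each block $\sigma$.
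\end{lemma}

\begin{proof}
Self-duality is a local property. At a cone point it holds because a local system on a lens space has $H^1=H^2=0$.

Near an open cell $\kappa=\tau'\times D(\tau)$, the sheaf is pulled back from that cell. Transport all the points $h(w,\sigma)$ of $\kappa$ to $V_\kappa$. By Lemma \ref{lem:collinear}(i), up to a bounded distance they depend only on $w$, so the sheaf is pulled back from the open simplex $\tau'$. By \ref{M1}, they lie near a geodesic, say at arclength $f(w)$. The eigenvectors $\xi_+,\xi_0,\xi_-$ of translation along this geodesic are uniformly independent in all the norms concerned, and their norms at $h(w)$ are comparable to $e^{f(w)},1,e^{-f(w)}$. Hence $\mathcal V=\mathcal V_+\oplus\R\oplus\mathcal V_-$.

Group the vertices $w$ of $\tau'$ into clusters on which $f$ has bounded differences, and number the clusters in increasing order. Let $x_j$ be the largest barycentric coordinate belonging to the $j$-th cluster. A structure map of $\mathcal V_+$ is nonzero exactly when the two cells have the same highest cluster. For $\mathcal V_-$ the same holds with the lowest cluster. So $\mathcal V_\pm$ is the sum over $j$ of the constant sheaves on the sets
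\[
\begin{aligned}
A_j^+&=\{x_j\geq x_i\text{ for }i<j,\ \ x_j>x_i\text{ for }i>j\},\\
A_j^-&=\{x_j>x_i\text{ for }i<j,\ \ x_j\geq x_i\text{ for }i>j\},
\end{aligned}
\]
extended by zero, and the pairing matches $A_j^+$ with $A_j^-$. The functions $x_j-x_i$ are part of a PL coordinate system. The constant sheaves on $[0,\infty)$ and $(0,\infty)$ are dual to each other on $\R$, and self-duality follows by taking products.

Now consider a block, with limit tree $\Gamma$. For a cell $\kappa$ of the block, let $I_\kappa\subset\Gamma$ be the path spanned by its medians. Consider
\[
0\to V_\kappa\to\bigoplus_{\text{vertices }p\in I_\kappa}(V,|\cdot|_p)\to\bigoplus_{\text{edges }c\subset I_\kappa}V\to0,
\]
where the second map takes differences and each edge has the quotient norm from its two endpoints. Splitting into $\xi_+,\xi_0,\xi_-$ shows that this sequence remains exact in the limit. We obtain a two-term resolution of $\mathcal V$ by constant sheaves on the subcomplexes $R_p$ and $R_c$ spanned by the cells with $p\in I_\kappa$ and $c\subset I_\kappa$, respectively.

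We have $p\in I_\kappa$ exactly when $\kappa$ meets the convex set of real weights for which every branch at $p$ weighs at most $9/2$. Indeed, the complementary open half-spaces are disjoint. Similarly, $c\subset I_\kappa$ exactly when $\kappa$ meets a hyperplane. The poset of simplices meeting a nonempty compact convex set is contractible, because their open stars cut a small convex neighborhood of that set into star-shaped pieces. So $R_p$ and $R_c$ have no higher cohomology, and $H^2(\sigma;\mathcal V)=0$.
\end{proof}

Let $\mathcal B_\sigma$ be the orthogonal complement of the cocycles among the $1$-cochains of a block $\sigma$. By Lemma \ref{lem:sheaf}, the rank of $d$ on these cochains does not drop in any limit. Hence, for every position of the five points,
\begin{equation}\label{eq:block}
\|b\|\leq C\,\|(db)|_\sigma\|\qquad(b\in\mathcal B_\sigma).
\end{equation}

\subsection{The signature operator}
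Define a symmetric operator $S$ on $\cC$ by $\langle Sa,b\rangle=\pm Q(a,b)$, with signs $-,-,+,+,-$ for $\deg a=0,\dots,4$. By \eqref{eq:local}, $Sd+d^*S=O(|\Omega|)$. Following \cite{HR}, put
\[
T=d+d^*+S .
\]
Given $\Lambda\geq1$, the \emph{end zone} is the part of $K$ within distance $\Lambda$ of $\partial K$. A marked connection is \emph{$\delta$-flat} if $|\Omega|<\delta$ everywhere and $|\Omega|<\delta\Lambda^{-2}$ on the end zone.

\begin{proposition}\label{prop:gap}
There is a universal $\delta_0$, and there is $\Lambda$ depending only on $\partial X$, such that for every $\delta$-flat marked connection with $\delta\leq\delta_0$ and every $u\in\cC$,
\begin{equation}\label{eq:gap}
\|u\|\leq\Lambda\|Tu\|,\qquad\|u\|_{K'}\leq C\|Tu\|,\qquad\textstyle\sum|\Omega||u|^2\leq C\delta\|Tu\|^2 .
\end{equation}
Here $K'$ is the part of $K$ at distance more than $\Lambda/2$ from $\partial K$.
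\end{proposition}

\begin{proof}
On $\cC\oplus\cC$, consider the mapping cone differential $\partial(a,b)=(da,Sa+d^*b)$. Then $\partial^2=O(|\Omega|)$, and $\partial+\partial^*$ acts on the diagonal as $T$.

For $N=N(\mathcal S)$, the pairs with $a$ supported in the interior of $N$ and $b$ supported in $N$ are preserved by $\partial$. In a limit with $|\Omega|\to0$, they form the mapping cone of Lefschetz duality for $\mathcal V$ on $N$, which is acyclic by Lemma \ref{lem:sheaf}. Therefore, if $N$ has bounded size and $|\Omega|$ is small, the Laplacian $\Delta_N$ of this subspace has a uniformly bounded inverse.

Define an operator $H$ by descending induction on the degree in the mapping cone. For a basis vector $z$, the vector $z'=z-H\partial z$ has bounded support and $\partial z'=O(|\Omega|)$. Choose $N$ of bounded size containing this support in its interior, and put $Hz=\partial_N^*\Delta_N^{-1}z'$. Then $H$ has bounded norm and range, and $\partial H+H\partial=1+O(|\Omega|)$. Pairing this identity with $z$ gives $\|z\|\leq C\|(\partial+\partial^*)z\|$.

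Away from a bounded neighborhood of $\partial K$ all these constants are universal, so $\|u\|\leq C\|Tu\|$ for $u$ supported there. For $u$ supported within distance $\Lambda/2$ of $\partial K$ we get $\|u\|\leq C'\|Tu\|$. Here $C'$ and the required bound on $|\Omega|$ depend only on $\partial X$.

Apply these two estimates to $\psi u$ and $(1-\psi)u$, where the cutoff $\psi$ vanishes near $\partial K$, equals $1$ on $K'$, and has slope $O(1/\Lambda)$. Since $[T,\psi]=O(1/\Lambda)$, the first two inequalities follow when $\Lambda$ is large. They imply the third.
\end{proof}

\subsection{Characteristic classes}
Let $A$ be $\delta_0$-flat. Lift each $A_{\kappa\kappa'}\in G\subset PSL_2(\C)$ to $SL_2(\C)$. The holonomy around a triangle then has trace close to $\pm2$, and these signs define a class $w_2(A)\in H^2(X;\Z/2)$.

\begin{lemma}\label{lem:p1}
The connection $A$ determines a vector bundle with a form of signature $(2,1)$ and a piecewise smooth connection, flat on $\partial K$, whose Pontryagin form $p_1$ satisfies
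\[
\int_\Delta B(\mathsf W\Omega\wedge\mathsf W\Omega)=-4\pi^2\int_\Delta p_1+O(|\Omega|^3)
\]
on each $4$-simplex. The number $\int_\Delta p_1$ is an analytic function of the holonomies around the triangles of $\Delta$.
\end{lemma}

\begin{proof}
At the point with barycentric coordinates $(x_\kappa)$, let $\Phi$ act on $\bigoplus_{\kappa\in\Delta}V_\kappa$ by $(\Phi\xi)_\kappa=\sum x_{\kappa'}A_{\kappa\kappa'}\xi_{\kappa'}$. After transport to the first vertex, $\Phi$ is close to an idempotent of rank three. Take the spectral subspace near $1$, with the projected connection and the form $\sum x_\kappa B$. This construction is compatible with faces. If $A=1+\alpha$ in the trivialization, the connection form is $\sum x_\kappa\alpha_{\kappa\kappa'}dx_{\kappa'}+O(\alpha^2)$. Hence the curvature is $\mathsf W\Omega+O(|\Omega|^2)$.
\end{proof}

We write $p_1(A)=\int_Kp_1$. This number is constant in families, because the boundary connection is flat and rigid. If $A$ takes values in $SO(2)$ and has Euler class $e'$, then $p_1(A)=e'^2$ and $w_2(A)=e'\bmod2$.

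Suppose that $A$ takes values in $SO(2)$ on a codimension zero submanifold $N$, with all marked points equal to $o$. On $N$, the curvature form and $\mathsf W\Omega$ are closed and have the same integrals over triangles. So they differ by the differential of a locally defined form of size $O(|\Omega|^2)$. By Stokes' theorem, the errors in Lemma \ref{lem:p1} over $N$ add up to $O(\sum_{\partial N}|\Omega|^3)$.

\section{The signature of an abelian connection}\label{sec:sign}

Suppose that $A$ takes values in $SO(2)$ and that all marked points equal $o$. The splitting $V=\C\oplus\R o$ gives $T=T_\C\oplus T_\R$, where $T_\C$ is Hermitian and $T_\R$ does not depend on $A$. For a flat connection, scaling $S$ toward zero shows that the signature of $T$ is that of $Q$ on second cohomology. In particular, $\sign T_\R=-\sigma(X)$.

\begin{proposition}\label{prop:sign}
There are universal $\delta_1,\epsilon_1>0$ with the following property. Suppose that $A$ is $\delta_1$-flat, has Euler class $e$ with $|e^2|<\epsilon_1$, and is flat on the last third of each cylinder and beyond. If $\ell$ is large in terms of $\Lambda$, then
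\[
\sign T_\C=\sigma(X)+2e^2-\rho(e).
\]
\end{proposition}

\begin{proof}
First consider closed manifolds with a fixed bound on the triangulation. We claim that, for sufficiently small $\sup|\Omega|$, the number $\sign T_\C$ vanishes whenever the manifold bounds together with its line bundle.

Suppose not, and take a sequence of counterexamples with $\sup|\Omega|\to0$. Triangulate the null-bordisms by Lemma \ref{lem:extend}. Interpolate the boundary connections by Whitney forms and extend them inside. Pass to a fine edgewise subdivision, joined to the given boundary by the collars used in Lemma \ref{lem:extend}. Then $\sup|\Omega|\to0$ on the bordisms as well.

Poincar\'e--Lefschetz duality is given by bounded chain maps and homotopies carried by stars of vertices. They can therefore be twisted by a unitary connection, with errors $O(\sup|\Omega|)$. So our sequence defines a Hilbert--Poincar\'e pair over a $C^*$-algebra $\prod M_{n_j}(\C)/\bigoplus M_{n_j}(\C)$. By \cite[Part I, Section 7]{HR}, the boundary of such a pair has signature zero in $K_0$. This signature is the difference of the positive spectral projections of $d+d^*+S$ and $d+d^*-S$, and the second operator is conjugate to $-T$. Taking ranks gives $\sign T_\C=0$ for all but finitely many terms, a contradiction.

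Hence $\sign T_\C$ defines a homomorphism on $\Omega_4(BU(1))\cong\Z^2$. It equals $\sigma$ for trivial connections, so it equals $\sigma+c\,e^2$ for a universal integer $c$.

Now choose $W$ and $m$ as in the definition of $\rho$, and give $-W$ cylinders, cones and its flat connection. Cut along the flat parts of the cylinders and reglue. This turns $m$ copies of the coned $X$, together with the coned $-W$, into the closed manifold $mX\cup-W$, together with flat suspensions of the $Y_i$. All the operators involved have a spectral gap independent of $\ell$. Rotate the two copies of each cylinder into one another, by an angle that varies slowly from $0$ to $\pi/2$. This conjugates one total operator into the other up to $O(1/\ell)$, so the total signatures agree. The suspensions contribute zero, and we get
\[
m\sign T_\C-\sigma_\chi(W)=m\sigma(X)-\sigma(W)+mc\,e^2 .
\]
Thus $\sign T_\C=\sigma(X)+c\,e^2-\rho(e)$. Since $2e^2-\rho(e)$ is an integer, so is $(c-2)e^2$. It vanishes if $\epsilon_1$ is small.
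\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We choose a small universal $\delta$, then a small universal $\epsilon$, and finally a large $\ell$. Since $0<e^2<\frac12$, the class $2e$ is nonzero on $\partial X$. So we may assume that $\chi_1$ has order greater than $2$. Choose a base point on $Y_1$ and a maximal tree in $K$. In case (b), choose the tree so that it restricts to a maximal tree of $N(F)$.

\subsection{The configuration space}
Let $\mathcal A$ be the set of $G_0$-valued connections that
\begin{itemize}
\item are trivial on the tree, and flat on the blocks and on $\partial K$;
\item have holonomy $\chi_1$ on $Y_1$, and holonomy conjugate to $\chi_i^{\pm1}$ on each other $Y_i$;
\item in case (b), take values in $SO(2)$ on $N(F)$.
\end{itemize}
This is a closed submanifold of some $G^m$. It is a product of copies of $G_0$, conjugacy classes, and a torus $SO(2)^\mu$. Here $\mu=0$ in case (a). In case (b), $\mu\leq C(g+1)$ is the first Betti number of the $1$-skeleton of $N(F)$ after the blocks are collapsed. The group $SO(2)$ acts on $\mathcal A$ by conjugation. The action is free, except at the $SO(2)$-valued connections, which are fixed.

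We mark each $A\in\mathcal A$ as follows. A cone point with $\chi_i\neq1$ gets the fixed point of its holonomy. On a slice, choose a block over each edge in order to transport along it. Let $x\in G_0$ be the holonomy, at a chosen root, of the loop formed by the edge $a$ and the tree of Lemma \ref{lem:lens}. Mark the root by $h=o+xo$, and transport $h$ along that tree. All other vertices get $o$. This marking is $SO(2)$-equivariant and is given by rational functions of $A$.

Put $c=-B(o,xo)$. The identity $x^2=(\tr x)(x-1)+x^{-1}$ gives
\begin{equation}\label{eq:mid}
\cosh\operatorname{dist}(h,xh)=\frac{3c+1+(c-1)\tr x}{2c+2}\leq\frac{3+|\tr x|}{2}.
\end{equation}

Let $\mathcal U\subset\mathcal A$ be the open set of $\delta$-flat connections with $p_1(A)=e^2$ and $w_2(A)=e\bmod2$. In case (b) we also require the Euler number on $F$ to be zero.

\subsection{The equation}
Put $\mathcal B=\bigoplus_\sigma\mathcal B_\sigma\subset\cC^1$. In case (b), the cycle $F$ defines a cocycle on the dual cells of $\cT$. Subdivide it, pull it back to $K$ by $\tau'\times D(\tau)\mapsto D(\tau)$, and multiply by $o$. This gives a cocycle $\omega\in\cC^2$ with bounded values, which is supported in the interior of $N(F)$ and vanishes on the blocks. It satisfies
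\[
Q(\omega,\omega)=-[F]^2=1,\qquad Q(\omega,\Omega)=0,\qquad Q(\omega,d\cC^1)=0 .
\]
In case (a), omit $\omega$ and $\lambda$ in what follows. Put
\[
\mathcal N=\cC^0\oplus d\mathcal B\oplus\R\omega\oplus\cC^3 .
\]

Let $u=y_0+u_2+y_3\in\Omega+\mathcal N$, where $u_2=\Omega+db+\lambda\omega$. On a block, $u_2=db$. So \eqref{eq:block} gives $|b|\leq C|u|$, and then $|\Omega|\leq C|u|$ outside the interior of $N(F)$. We have
\[
\langle Tu,u\rangle=Q(u_2,u_2)+2\langle du_2,y_3\rangle .
\]
Expand this using \eqref{eq:local} and Lemma \ref{lem:p1}. Inside $N(F)$, the cochain $\Omega$ is a closed multiple of the parallel vector $o$. So the errors that are quadratic or cubic in $\Omega$ do not occur there. Every remaining error is $O(\sum|\Omega||u|^2)$, and \eqref{eq:gap} gives
\begin{equation}\label{eq:energy}
\bigl|\langle Tu,u\rangle+4\pi^2e^2-\lambda^2\bigr|\leq C\delta\|Tu\|^2 .
\end{equation}
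Let $P$ be the positive spectral projection of $T$. Since $T$ is uniformly bounded,
\begin{equation}\label{eq:P}
\|Tv\|^2\leq C\bigl(C\|Pv\|^2-\langle Tv,v\rangle\bigr)\qquad(v\in\cC).
\end{equation}
For small $\delta$ we conclude that
\begin{equation}\label{eq:apriori}
\|Tu\|^2+\lambda^2\leq C\bigl(e^2+\|Pu\|^2\bigr).
\end{equation}
The same computation for $u\in\mathcal N$ gives \eqref{eq:apriori} without the term $e^2$, so $P$ is injective on $\mathcal N$.

The orthogonal complement of $P\mathcal N$ in the image of $P$ is therefore an equivariant vector bundle $\mathcal E$ over $\mathcal U$. Let $u(A)\in\Omega+\mathcal N$ be the element that minimizes $\|Pu\|$. Our equation is the vanishing of the section
\[
s(A)=Pu(A)\in\mathcal E .
\]

\begin{proposition}\label{prop:closed}
If $\ell$ is large, every $A\in\mathcal U$ with $\|s(A)\|\leq1/\ell$ is $\delta/2$-flat. Moreover, as $\ell\to\infty$, its curvature tends to zero beyond the middle of each cylinder.
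\end{proposition}

\begin{proof}
Put $u=u(A)$. By \eqref{eq:apriori} and \eqref{eq:gap}, we have $|\Omega|\leq C(\sqrt\epsilon+1/\ell)<\delta/2$ outside the end zone, and $\|u\|\leq C\Lambda$. It remains to prove the second assertion.

Take a sequence with $\ell\to\infty$. The inner half of a cylinder contains a stretch of length $\lfloor\sqrt\ell\rfloor$ on which $\|u\|$ and $\|\Omega\|$ tend to zero. Consider the middle slice of this stretch. Write the transports along its edges in frames adapted to the marking. By Lemma \ref{lem:collinear}(ii) and \eqref{eq:mid}, they satisfy the hypotheses of Lemma \ref{lem:lens}, so they are bounded. By Lemma \ref{lem:collinear}(i), the connection converges to a flat one on the regular neighborhood of this slice.

Let $E\cong Y_i\times[0,1]$ be the part of $K$ beyond the slice. The flat connections at the two ends of $E$ have finite holonomy, so they preserve negative lines. Extend these lines over $E$. Up to $o(1)$, the integral $\int_Ep_1$ equals $\int\alpha\wedge\alpha$, where $\alpha$ is a compactly supported Euler form on $Y_i\times(0,1)$. The latter integral is zero, so $\int_Ep_1\to0$.

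Let $\psi$ increase linearly from $0$ to $1$ along the stretch, and let it be constant elsewhere. The Cauchy integral formula gives $\|[P,\psi]\|\leq C\Lambda^2\|[T,\psi]\|\to0$, so $\|P\psi u\|\to0$. The computation leading to \eqref{eq:energy}, carried out on $E$, gives
\[
|\langle T\psi u,\psi u\rangle|\leq C\delta\|T\psi u\|^2+o(1).
\]
Now \eqref{eq:P} and \eqref{eq:gap} show that $\psi u\to0$.
\end{proof}

\subsection{The reducible solution}

\begin{lemma}\label{lem:red}
The section $s$ has exactly one zero fixed by $SO(2)$. There the invariant part of its derivative is an isomorphism, and the remaining part has complex index $\nu=-\beta(X,e)-\mu$.
\end{lemma}

\begin{proof}
We have
\begin{align*}
\dim\mathcal A&=\dim\cC^1-\dim\mathcal B-\dim\cC^0+1-2\mu,\\
\operatorname{rank}\mathcal E&=\tfrac12(\dim\cC+\sign T)-\dim\cC^0-\dim\mathcal B-b_2^--\dim\cC^3 .
\end{align*}
The difference is $1+b_2^--\frac12(\chi(\cC)+\sign T)-2\mu$. At a fixed point all marked points equal $o$, and the count splits into two parts. The part with coefficients $\R o$ has Euler characteristic $b_2+2$ and signature $-\sigma(X)$, so its index is zero. The part with coefficients $\C$ has complex index
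\begin{equation}\label{eq:nu}
-\tfrac12\bigl(b_2+2-n(e)+\sign T_\C\bigr)-\mu .
\end{equation}

The Euler class $e'$ of a fixed point of $\mathcal U$ satisfies $e'^2=e^2$, $e'\equiv e\bmod2$, and $e'|_{Y_1}=e|_{Y_1}\neq-e|_{Y_1}$. In case (a) this gives $e'=e$. In case (b), $e'-e$ comes from a relative class, so its square is an integer. It lies in the positive definite complement of $[F]$ and has square at most $4e^2<1$. So again $e'=e$.

Since $H_1(X)=0$, such a connection is determined by its curvature. The curvature lies in the affine space of cocycles that vanish on the blocks and on $\partial K$ and represent $2\pi e$, and every element of this space occurs. On this space the equation is affine linear and involves only $T_\R$. The identity \eqref{eq:energy} holds there with no error term and no smallness assumption. Hence the linear part of the equation is injective, and therefore bijective. The unique solution satisfies \eqref{eq:apriori}. The proof of Proposition \ref{prop:closed} applies to it, with $\int_E\mathsf W\Omega\wedge\mathsf W\Omega\to0$ by Stokes' theorem. So it lies in $\mathcal U$.

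Its curvature is exact and $o(1)$ on the outer half of each cylinder. Cutting off a primitive deforms it, through $\delta$-flat connections, to one that is flat on the last third and beyond. This does not change $\sign T_\C$. Proposition \ref{prop:sign} and \eqref{eq:nu} now give the value of $\nu$.
\end{proof}

\subsection{Counting the ends}
It suffices to show that $\nu\leq0$. Suppose that $\nu\geq1$. A connected sum with $\CP^2$, made away from $F$, preserves the hypotheses and $\mu$, and it raises $\beta$ by one. So we may assume that $\nu=1$.

Take finitely many equivariant polynomial maps $\theta_j$ from $G^m$ to the space of all cochains, generating the module of such maps that vanish on the fixed set of $\mathcal A$. Their values span at every free point. Their derivatives realize every equivariant linear map on the normal space at the fixed zero. Add to $s$ the projection to $\mathcal E$ of
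\[
\sum_j\eta_j\,\frac{\theta_j}{1+\|\theta_j\|^2},\qquad\sum|\eta_j|\leq1/\ell .
\]
For generic $\eta$, the zero set $\mathcal Z$ is a smooth surface on which $SO(2)$ acts freely except at one fixed point. So $\mathcal Z/SO(2)$ is a $1$-manifold with exactly one boundary point. By Proposition \ref{prop:closed}, $\mathcal Z$ is closed in $G^m$.

\begin{claim}\label{claim}
Let $A(t)$ be a point of $G^m$ whose coordinates are convergent real Laurent series with finite principal part. If $A(t)\in\mathcal Z$ for small $t>0$, then $A(t)\in\mathcal Z$ for small $t<0$.
\end{claim}

\begin{proof}
The trace of the holonomy around a triangle is a bounded Laurent series, so it stays close to $3$ for $t<0$. Elements of $G\setminus G_0$ have trace at most $-1$. Hence the components of $G$ containing the $A_{\kappa\kappa'}(t)$ form a $\Z/2$-cocycle. It vanishes on the tree, and $H^1(X;\Z/2)=0$, so $A(t)$ takes values in $G_0$. The other conditions defining $\mathcal A$ are polynomial identities. Thus $A(t)\in\mathcal A$ for small $t<0$.

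It follows that the marking is defined on both sides of $t=0$. The norms are positive definite on both sides, and their coefficients are Laurent series. A Laurent series that is positive on both sides of $0$ has a Laurent square root. So the Gram--Schmidt process gives orthonormal frames that are Laurent in $t$.

In these frames $\Omega$, $d$ and $Q$ are Laurent series. They are bounded for $t>0$, so they are analytic at $0$. The subspaces $\cC$ and $\mathcal N$ are defined by linear algebra over Laurent series, so they also extend analytically to $t=0$. By Proposition \ref{prop:closed} and continuity, $A(t)$ is $\delta$-flat for small $t<0$.

The number $p_1(A(t))$ and the Euler number on $F$ are analytic at $0$ and constant for $t>0$, so they are constant. Next, let $t$ pass from positive to negative values along a small complex half-circle. The traces of the triangle holonomies remain close to $3$, so $w_2$ does not change either. Hence $A(t)\in\mathcal U$.

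Finally, $T$ is invertible at $t=0$ by \eqref{eq:gap}, so $P$ is analytic there. The perturbed section is therefore a Laurent series in $t$. It vanishes for $t>0$, so it vanishes identically.
\end{proof}

Let $\pi\colon G^m\to\R^M$ be given by generators of the ring of $SO(2)$-invariant polynomials. This map is proper and separates orbits, so $\pi(\mathcal Z)\cong\mathcal Z/SO(2)$ is a closed curve in $\R^M$. It is globally subanalytic, because it is defined by semialgebraic conditions together with the analytic function $\varphi$ on a compact interval. Such a curve has finitely many components and ends, and each end has a convergent Puiseux parametrization \cite{vdD}. Since there is exactly one boundary point, the number of ends is odd.

Parametrize an end by a Laurent series $\gamma(t)$, $t>0$, that is primitive, meaning injective on a punctured complex disk. Then $t<0$ gives a different half-branch, which depends only on the end. This pairs half-branches with each other. We show that the second half-branch also lies in $\pi(\mathcal Z)$.

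Along the end, some coordinate $x\in G_0$ is unbounded. Write $xo=z+co$. The invariant $c$ is a Laurent series with a pole, so $|z|=c\sqrt{1-c^{-2}}$ is a Laurent series too. In each orbit, choose the representative with $z>0$. If $f$ is a complex matrix coefficient of weight $k\geq0$, then $f=(f\bar z^k)/|z|^k$, and $f\bar z^k$ is invariant. Negative weights follow by conjugation. So $\gamma$ lifts to a Laurent arc $A(t)$, and Claim \ref{claim} shows that $\gamma(t)\in\pi(\mathcal Z)$ for small $t<0$.

The number of ends is therefore even. This contradiction completes the proof of Theorem \ref{thm:main}. \qed

\section{Proofs of Theorems \ref{thm:MY} and \ref{thm:genus}}\label{sec:app}

We may assume that $\epsilon<1/4$ and that the definite manifolds below are positive definite.

\subsection{Embedded surfaces}

\begin{proof}[Proof of Theorem \ref{thm:genus}]
Put $a=[\Sigma]$, $s=a^2$, $\eta=\sqrt\epsilon/2$ and $N=\lceil(\sqrt r/\eta)^r\rceil$. We may assume that $s\geq4N^2$.

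The flat torus $H_2(Z;\R)/H_2(Z;\Z)$ has volume $1$. A ball of radius $\eta/2$ embeds in it and has volume at least $1/N$. So two of the points $j\eta a/N$, $0\leq j\leq N$, are within distance $\eta$. This gives an integral class $x$ with $|x-t_0a|\leq\eta$ for some $t_0\in[\eta/N,\eta]$. Write $x=ta+z$ with $z\perp a$. Then
\[
|z|\leq\eta,\qquad\frac{\eta}{2N}\leq t\leq\frac{3\eta}{2}<\frac12 .
\]

Let $m=s+1$, let $D$ be the disk bundle over $S^2$ of Euler number $-m$, and put $X=Z\#D$. Tubing $\Sigma$ to the zero section gives a surface $F$ of genus $g$ and square $-1$. Put $k=x\cdot a=ts$. Let $e\in H^2(X;\Z)$ be dual to $x$ on $Z$ and take the value $-k$ on the zero section. Then $\langle e,[F]\rangle=0$, and
\[
e^2=x^2-\frac{k^2}{m}=z^2+\frac{t^2s}{m}\in(0,\epsilon).
\]
Since $0<k<m$, we have $n(e)=1$ and $\rho(e)=2k(m-k)/m-1$ by \cite[Lemma 3.1]{CG}. Theorem \ref{thm:main}(b) gives
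\[
r+1+e^2+C(g+1)\geq\frac{k(m-k)}{m}\geq\frac k2\geq\frac{\eta s}{4N}.
\]
Together with the case $s<4N^2$, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:slice}]
The cuspidal curve $x^d=y^{d-1}z$ shows that the mirror image of $T_{d,d-1}$ bounds a disk of degree $d$ in $\CP^2\setminus B^4$. A surface as in the corollary would therefore give a closed surface of genus $g$ and square at least $d^2$ in $Z\#\CP^2$. Theorem \ref{thm:genus} then bounds $d$.
\end{proof}

\subsection{The number of lens spaces}
Let $X$ be as in Theorem \ref{thm:MY}, and put $H=H^2(X;\Z)$. Coning off the boundary gives an orbifold, on which each $e\in H$ defines a line bundle $L$. The moduli space of self-dual connections on $L\oplus\R$ has odd expected dimension \cite{FS}
\begin{equation}\label{eq:R}
R(e)=2e^2-3+n(e)-\rho(e)=2\beta(X,e)+2n(e)-2r-5 .
\end{equation}
Theorem \ref{thm:main}(a) is thus a lower bound for $R(e)$. The next lemma is the upper bound of Fintushel and Stern, with their compactness hypothesis removed by Donaldson's counting argument \cite{Don}, \cite[Section 9.2]{DK}.

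\begin{lemma}\label{lem:FS}
If $e\neq0$ and $\pm e$ are the only shortest vectors of $e+2H$, then $R(e)\leq-1$.
\end{lemma}

\begin{proof}
Suppose that $R(e)=2h-1>0$, and choose a generic metric. The moduli space is orientable and has a single reducible point. After a local perturbation, its link is $\CP^{h-1}$.

The lower strata of the Uhlenbeck compactification have the same $w_2$ on $X$ and smaller energy. They contain no reducible connections, because $e$ is shortest. They contain no flat connections, because $\pi_1(X)=1$ and $w_2\neq0$. So they are regular. Each bubble at a smooth point lowers the dimension by $8$. Bubbling at a cone point lowers it by at least $2$, since non-flat instantons on $S^4/\Z_p$ are regular and can be dilated, and the gluing parameter has positive dimension.

Choose $h-1$ surfaces in $X$, in general position, on which $e$ is nonzero. Intersect the moduli space with generic divisors representing multiples of their $\mu$-classes. A bubble lies on at most two of the surfaces, so the resulting $1$-manifold misses the lower strata. Its boundary lies in the link $\CP^{h-1}$, where each $\mu$-class is a nonzero multiple of the generator. The signed count of boundary points is then nonzero, a contradiction.
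\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:MY}]
Let $H_\epsilon\subset H$ be the sublattice generated by the classes of square less than $\epsilon$, and let $k\leq r$ be its rank. Choose $v_1,\dots,v_k$ successively, with $v_j$ a shortest class of $H$ outside the real span of the earlier ones. Then $v_j^2<\epsilon$. The convex hull of the $\pm v_j$ has no nonzero lattice point in its interior. So, by Minkowski's theorem, the $v_j$ span a sublattice of index $I\leq r!$ in $H_\epsilon$.

Suppose that $v'\in v_j+2H$ satisfies $v'\neq\pm v_j$ and $v'^2\leq v_j^2$. Then both classes $(v_j\pm v')/2$ are shorter than $v_j$, and their sum is $v_j$. This contradicts the choice of $v_j$. So Theorem \ref{thm:main}(a) and Lemma \ref{lem:FS} both apply to $v_j$, and \eqref{eq:R} gives
\begin{equation}\label{eq:support}
n(v_j)\leq r+2 .
\end{equation}
We divide the boundary components into three types.

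\vspace{1mm}
\textbf{Type 1:} some $v_j$ is nonzero on $Y_i$. By \eqref{eq:support}, there are at most $r(r+2)$ of these.

\vspace{1mm}
\textbf{Type 2:} every $v_j$ vanishes on $Y_i$, but $H_\epsilon$ does not. Then $|H_1(Y_i)|$ shares a prime factor with $I$. Since $I\leq r!$, there are at most $r-1$ such primes. The restriction $H\to\bigoplus H^2(Y_i;\Z)$ is onto, so each prime divides at most $r$ of the orders. Hence there are at most $r(r-1)$ components of this type.

\vspace{1mm}
\textbf{Type 3:} $H_\epsilon$ vanishes on $Y_i$. Fill every boundary component with a positive definite linear plumbing whose weights are at least $2$. Its lattice $Q_i$ has no vector of square $1$. By Donaldson's theorem \cite{Don}, the resulting closed manifold has lattice $\Z^M$, with standard basis $e_1,\dots,e_M$. Restriction to $X$ is the orthogonal projection to a subspace of dimension $r$, so
\[
\sum_l(e_l|_X)^2=r .
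\]
Call $l$ \emph{large} if $(e_l|_X)^2\geq\epsilon$. There are at most $r/\epsilon$ large indices. If $l$ is not large and $Y_i$ is of type 3, then $e_l$ vanishes on $Y_i$. Its projection to $Q_i\otimes\R$ is then a vector of $Q_i$ of square at most $1$, hence zero. So the mutually orthogonal nonzero lattices $Q_i$ of type 3 all lie in the span of the large basis vectors. There are at most $r/\epsilon$ of them.

\vspace{1mm}
Adding the three bounds gives $n\leq2r^2+(1+\epsilon^{-1})r$.
\end{proof}

\begin{remark}
If $r=1$, a generator of $H$ has square $1/|H_1(\partial X)|$ and is nonzero on every $Y_i$. So \eqref{eq:support} gives $n\leq3$ whenever $|H_1(\partial X)|>1/\epsilon$, as stated in the introduction.
\end{remark}

\end{document}
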